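\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fr}{\mathfrak}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
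\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Theta periods and the linear independence of compact flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of the unitary group of a hermitian space over a CM field. We prove that any finite number of distinct $\Gamma$-compact maximal flats become linearly independent in the rational homology of a congruence cover. We deduce that the same holds in a finite cover for all arithmetic lattices in $\Sp_{2g}(\R)$ and in $\SO(p,q)$ with $p+q\neq4,8$. In rank one this is a statement about closed geodesics in real and complex hyperbolic manifolds, and it implies that every non-elementary subgroup of the lattices in question has infinite virtual first Betti number. The proof separates flats by the $\ell$-adic singularities of their theta periods.
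\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the homological relations among the flat tori of a locally symmetric space. We begin with the problem and its background, and then state our results.

Let $\cD$ be a symmetric space of non-compact type and rank $r$, and let $\Gamma$ be a lattice acting on $\cD$. A maximal flat $A\subset\cD$ is \emph{$\Gamma$-compact} if its stabilizer in $\Gamma$ acts cocompactly on it. If $\Gamma'\subset\Gamma$ is torsion-free of finite index, then the elements of $\Gamma'$ which translate $A$ form a group isomorphic to $\Z^r$, and the quotient torus defines, up to sign, a class
\[ [A]\in H_r(\Gamma'\backslash\cD,\Q). \]
There are infinitely many tori and the homology is finite-dimensional, so these classes satisfy many relations. The problem is whether a finite set of flats can remain dependent in all covers.

\begin{question}
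Given distinct $\Gamma$-compact maximal flats $A_1,\dots,A_m$, is there a $\Gamma'$ for which $[A_1],\dots,[A_m]$ are linearly independent?
\end{question}

In rank one the flats are the axes of loxodromic elements, and the answer is positive whenever $\Gamma$ virtually retracts onto its quasiconvex free subgroups (cf.\ \cite{LR}). This covers compact arithmetic real hyperbolic manifolds defined by quadratic forms, by Bergeron, Haglund and Wise (\cite{BHW}), and closed hyperbolic $3$-manifolds, by Agol (\cite{Ag}). These results rest on actions on cube complexes. They do not apply to complex hyperbolic manifolds of dimension at least $2$, and they are not known for the higher-dimensional real hyperbolic manifolds defined by quaternion algebras. For the latter, and for ball quotients of the simplest type, some congruence cover has positive first Betti number (\cite{RV}, \cite{Ka}), but this gives no information on prescribed geodesics.

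In higher rank, Pettet and Souto showed that compact flats are not peripheral (\cite{PS}). Avramidi and Nguyen-Phan proved that flat tori span subspaces of unbounded dimension in the homology of congruence subgroups of $\SL_n(\Z)$ (\cite{AN}). Related results are due to Zschumme for products of hyperbolic planes (\cite{Zs}), to Tshishiku for certain non-uniform lattices in $\SO(p,q)$ (\cite{Ts}), and to Studenmund and Tshishiku (\cite{ST}). These works detect flats by intersecting them with totally geodesic submanifolds of complementary dimension, in the manner of Millson and Raghunathan (\cite{MR}). For many lattices there are no such submanifolds.

We answer the Question for a large class of arithmetic groups, uniform or not. Let $F$ be a totally real field, $E/F$ a CM extension and $V$ a non-degenerate hermitian space over $E$ which is not totally definite. Put $G:=\U(V)$ and let $\cD$ be the symmetric space of $G(F\otimes\R)$.

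\begin{theorem} \label{main-thm}
Let $\Gamma\subset G(F)$ be an arithmetic subgroup and let $A_1,\dots,A_m$ be distinct $\Gamma$-compact maximal flats in $\cD$. There is a compact open subgroup $K\subset G(\A_{F,f})$ such that $[A_1],\dots,[A_m]$ are linearly independent in $H_r(\Gamma'\backslash\cD,\Q)$ for every torsion-free subgroup $\Gamma'$ of finite index in $\Gamma\cap K$.
\end{theorem}

The flats may be $\Gamma$-equivalent, so the theorem applies in particular to different lifts of one torus. By restricting to subgroups of the same real rank we obtain the following result.

\begin{theorem} \label{classical-thm}
The Question has a positive answer for every arithmetic lattice in $\Sp_{2g}(\R)$ with $g\geq1$, and in $\SO(p,q)$ with $p,q\geq1$, $p+q\geq3$ and $p+q\neq4,8$.
\end{theorem}

If the rank is at least $2$ then, by Margulis's arithmeticity theorem, this covers all lattices in these groups. In rank one there is a consequence for arbitrary subgroups. Recall that a lattice in $\SU(n,1)$ is \emph{of the simplest type} if it arises from a space $V$ as above.

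\begin{corollary} \label{thin-coro}
Let $\Gamma$ be an arithmetic lattice of the simplest type in $\SU(n,1)$, or an arithmetic lattice in $\SO(n,1)$ with $n\geq2$ and $n\neq3,7$. For every $m\geq1$, every non-elementary subgroup of $\Gamma$ has a subgroup of finite index which surjects onto $\Z^m$.
\end{corollary}

McReynolds and Spitler ask whether the finitely generated Zariski dense subgroups of infinite index in the Picard modular groups in $\SU(2,1)$ virtually surject onto $\Z$ (\cite[Remark 1.4(3)]{MS}). Corollary \ref{thin-coro} shows that they even have infinite virtual first Betti number.

Here is an outline of the proof. The theta forms of Kazhdan, Borel--Wallach and Anderson (\cite{Ka}, \cite[Ch.\ VIII]{BW}, \cite{An}) attach a closed $r$-form $\eta_u$ on $\cD$ to each vector $u$ in the finite part of the Weil representation. Averaging $\eta_u$ over $A$ gives a linear form $P_A(u)$, and we must show that the $P_{A_i}$ are linearly independent.

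The first step is to check that $P_A\neq0$. Toric periods of theta series are governed by central $L$-values and local root numbers (see \cite{BFG}), but we argue directly. We choose levels modulo which the translation group of $A$ has very small image, an idea that we take from Rohrlich (\cite{Ro}). We then estimate the norm of the sum of the translates of one theta functional, much as Faure, Nonnenmacher and De Bi\`evre do for quantum cat maps with short periods (\cite{FND}). This occupies Sections \ref{moduli-sec} and \ref{single-sec}.

The second step, in Section \ref{separation-sec}, separates different flats. At a split place, $P_A$ gives distributions on an $\ell$-adic vector space. A neighbourhood of width $\epsilon$ of an eigenhyperplane of $A$ receives mass of order $\epsilon^{1/2}$ from $P_A$. It receives only $O(\epsilon)$ from a flat which does not share this hyperplane.

We stress two limits of our results. They concern finitely many chosen flats in $\cD$, and say nothing about all lifts of a torus to a given cover. Moreover, they do not settle the Question for the remaining families of lattices, such as unitary groups over non-commutative division algebras with an involution of the second kind.

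\vskip 2mm

\noindent\emph{Notation and conventions.} The adeles of $\Q$ and $F$ are $\A$ and $\A_F$, and a subscript $f$ denotes the finite part. The letter $\ell$ stands for a prime number. We write $\cS(Y)$ for the space of Schwartz--Bruhat functions on $Y$ and $\widehat B$ for the profinite completion of an abelian group $B$. For a number field $L$ we let $H(\tau)$ be the multiplicative Weil height of $\tau\in L$ relative to $L$. Thus $H(\tau)$ is the norm of the denominator ideal of $\tau$ times $\prod_{\sigma:L\hookrightarrow\C}\max(1,|\sigma\tau|)$.

\section{Compact flats in unitary groups} \label{flats-sec}

\subsection{Basic definitions}

After multiplying the hermitian form by an element of $F^\times$, we may assume that its signature $(p_v,q_v)$ satisfies $p_v\geq q_v$ at each real place $v$. Then $r=\sum_vq_v$, and $\cD$ is the product over $v$ of the spaces of maximal negative subspaces of $V_v$. Put $G_\infty:=G(F\otimes\R)$ and $V_\R:=V\otimes_\Q\R$.

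A maximal flat $A$ is given by an orthogonal decomposition
\[ V_\R=(I_1^+\oplus I_1^-)\perp\dots\perp(I_r^+\oplus I_r^-)\perp\Pi, \]
where $I_j^+$ and $I_j^-$ are isotropic complex lines in one of the $V_v$ and $\Pi$ is positive definite. For $s\in\R^r$ let $a_s\in G_\infty$ act by $e^{\pm s_j}$ on $I_j^\pm$ and trivially on $\Pi$. The flat is the product of the geodesics joining $I_j^-$ to $I_j^+$, and the $a_s$ act simply transitively on it. We call the $I_j^\pm$ the \emph{lines of $A$}. They determine $A$, and an element of $G_\infty$ translates $A$ if and only if it preserves each of them.

\subsection{Blocks}

Suppose that $A$ is $\Gamma$-compact, and let $\Delta\simeq\Z^r$ be a subgroup of $\Gamma$ acting cocompactly on $A$ by translations. We shall freely replace $\Delta$ by subgroups of finite index.

\begin{lemma} \label{block-lemma}
There is an orthogonal decomposition $V=V_0\perp V_1\perp\dots\perp V_n$, together with fields $E\subset L_b\subset\End_E(V_b)$ for $1\leq b\leq n$, with the following properties.
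\begin{enumerate}
\item The space $V_0$ is totally positive definite, and each pair $I_j^\pm$ lies in some $V_{b,\R}$ with $b\geq1$. Each such $V_{b,\R}$ contains at least one pair.
\item For $b\geq1$ the space $V_b$ is an isotypic component of the $E[\Delta]$-module $V$, the image of $E[\Delta]$ in $\End_E(V_b)$ is $L_b$, and $\dim_{L_b}V_b=1$. This remains true for all subgroups of finite index in $\Delta$.
\item After shrinking $\Delta$, it acts trivially on $V_0$ and is a product of subgroups $\Delta_b\subset\cO_{L_b}^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\Delta$ commute and are semisimple. Hence they generate over $E$ a product of fields, which is stable under the adjoint involution. Let $\chi_j$ be the character of $\Delta$ on $I_j^+$. The $\log|\chi_j|$ form a basis of $\mathrm{Hom}(\Delta,\R)$. So the lines of $A$ are exactly the weight spaces in $V_\R$ with non-unitary character.

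Let $V_1,\dots,V_n$ be the isotypic components whose real span contains a line of $A$, and let $L_b$ be the corresponding fields. That line is a full weight space, so $\dim_{L_b}V_b=1$. The same argument applies to a subgroup of finite index, which acts on $V_b$ through a subfield of $L_b$. This gives (2).

Every $\gamma\in\Delta$ has determinant $\pm1$ on the $\Q$-vector space $V_b$. By the independence of the $\log|\chi_j|$, the space $V_{b,\R}$ contains $I_j^+$ if and only if it contains $I_j^-$. Thus $V_b$ is not orthogonal to itself. Its idempotent is therefore self-adjoint, and $V_b$ is orthogonal to all other components. The sum $V_0$ of the remaining components has real span inside $\Pi$, which gives (1).

By Kronecker's theorem, $\Delta$ has finite image on $V_0$, and we may assume that this image is trivial. The group of unitary elements of $\cO_{L_b}^\times$ acts properly by translations on the factor of $A$ belonging to $V_b$. Its rank is thus at most the number of pairs in $V_{b,\R}$. It follows that $\Delta$ has finite index in the product of these groups, and (3) follows.
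\end{proof}

\begin{definition}
The pairs $(V_b,L_b)$ with $b\geq1$ are the \emph{blocks} of $A$. We write $T_b$ for the $F$-torus of unitary elements of $L_b$ and put
\[ Z_A:=\U(V_0)\times T_1\times\dots\times T_n\subset G. \]
\end{definition}

The group $Z_A(F)$ acts on $A$ by translations. The lines of $A$ are the isotropic eigenlines of the fields $L_b$. Consequently, if every block of $A$ is a block of $A'$ then $A=A'$.

\section{Theta forms and their periods} \label{theta-sec}

\subsection{Review of the Weil representation} \label{weil-subsec}

Fix $\delta\in E^\times$ with $\bar\delta=-\delta$, and view $V$ as a symplectic space over $\Q$ by means of $\{x,y\}:=\mathrm{Tr}_{E/\Q}(\delta\cdot(x,y))$. Let $\psi$ be the standard character of $\A/\Q$. A decomposition $V=Y\oplus Y'$ into Lagrangian subspaces gives Heisenberg operators $\rho(w)$, for $w\in V\otimes\A$, on $\cS(Y\otimes\A)=\cS_\infty\otimes\cS_f$. The space $Y$ acts by translations, $Y'$ acts by multiplication by characters, and
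\[ \rho(w)\rho(w')=\psi\bigl(\tfrac12\{w,w'\}\bigr)\rho(w+w'). \]
The functional $\Theta(\varphi):=\sum_{y\in Y}\varphi(y)$ is invariant under $\rho(V)$. Up to a unitary isomorphism respecting the factorization into local components, these data do not depend on $Y$ and $Y'$ (\cite{We}).

We use the following standard facts. See \cite{Ku} and \cite[\S3]{GR} for the splitting, and \cite[Ch.\ VIII]{BW} or \cite{BMM} for the archimedean theory.

\smallskip

(W1) There is a unitary representation $\omega=\omega_\infty\otimes\omega_f$ of $G(\A_F)$ on $\cS_\infty\otimes\cS_f$ such that $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$ and $\Theta$ is $G(F)$-invariant. Every vector of $\cS_f$ has open stabilizer.

\smallskip

(W2) Let $v$ be a real place of signature $(p,q)$, and fix a base point with stabilizer $\U(p)\times\U(q)$. For one of the two identifications $E_v\simeq\C$, the Fock model of $\omega_v$ is $\C[x_1,\dots,x_p,y_1,\dots,y_q]$ with the following action. The $x_i$ span the standard representation of $\U(p)$, and the $y_j$ span the dual of that of $\U(q)$. An element $(k_1,k_2)$ acts by linear substitution multiplied by $\det(k_1)^{n_v}\det(k_2)^{n_v-1}$, for some $n_v\in\Z$. The standard basis vectors $Z_{ij}$ and $\bar Z_{ij}$ of the complexified tangent space act by fixed non-zero multiples of $x_iy_j$ and $\partial^2/\partial x_i\partial y_j$.

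We may twist $\omega$ by an automorphic character of the determinant, with arbitrary archimedean components. We use this freedom to arrange that $n_v=0$ for all $v$.

\smallskip

(W3) If $V=V'\perp V''$ then $\rho$, $\Theta$ and the restriction of $\omega$ to $\U(V')\times\U(V'')$ are the tensor products of data for $V'$ and $V''$ which satisfy (W1) and (W2), again with $n_v=0$.

\smallskip

(W4) If a finite place $v$ of $F$ splits as $w\bar w$ in $E$, then $G(F_v)=\GL(V_w)$ and $\cS_f\simeq\cS(V_w)\otimes\cS^v$. Here $\cS^v$ is a representation of the finite adelic points away from $v$, and
\[ \omega_v(g)f=\mu(\det g)\,|\det g|^{-1/2}\,f\circ g^{-1} \]
for a unitary character $\mu$.

\subsection{The forms $\eta_u$}

In the notation of (W2), let $\zeta_{ij}$ be dual to $Z_{ij}$ and set
\[ \vartheta_j:=\sum_ix_i\zeta_{ij},\qquad\phi_v:=\vartheta_1\wedge\dots\wedge\vartheta_q. \]
Since $n_v=0$, the cochain $\phi_v$ is invariant under $\U(p)\times\U(q)$. It does not involve the $y_j$, so its differential is a multiple of $\sum_jy_j\vartheta_j\wedge\phi_v=0$. The product of the $\phi_v$ therefore defines a closed $\cS_\infty$-valued $r$-form $\Phi$ on $\cD$ with $g^*\Phi=\omega_\infty(g)\Phi$ for $g\in G_\infty$. For $u\in\cS_f$ put
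\[ \eta_u:=\Theta(\Phi\otimes u). \]
This is a closed $r$-form on $\cD$. By (W1),
\begin{equation} \label{equivariance-eq}
g^*\eta_{\omega_f(g)u}=\eta_u\qquad\text{for all $g\in G(F)$}.
\end{equation}

In the situation of (W3), the explicit formula shows that $\Phi$ restricts, on the product of the two smaller symmetric spaces, to a non-zero multiple of the product of their forms. For a totally definite space the form is just the Gaussian $1$ of the Fock model.

Now let $A$ be a maximal flat. Take the base point on $A$, and take bases adapted to the planes $I_j^+\oplus I_j^-$. Then
\[ \Phi|_A=\omega_\infty(a_s)\varphi_A\,ds_1\wedge\dots\wedge ds_r, \]
where $\varphi_A$ is a non-zero multiple of the product of the $r$ variables $x$ belonging to these planes. Each of these variables is a lowest weight vector of weight $2$ for the corresponding $\SU(1,1)$. Hence
\begin{equation} \label{positive-eq}
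\langle\omega_\infty(a_s)\varphi_A,\varphi_A\rangle=\|\varphi_A\|^2\prod_{j=1}^r(\cosh s_j)^{-2}>0.
\end{equation}

\subsection{Periods}

Let $A$ be $\Gamma$-compact. Every $u\in\cS_f$ is fixed by a subgroup $\Delta'$ of finite index in $\Delta$. We define a linear form $P_A$ on $\cS_f$ by
\[ P_A(u):=\frac1{\mathrm{vol}(\Delta'\backslash A)}\int_{\Delta'\backslash A}\eta_u. \]
This is the mean value of a periodic function on $A$, so it does not depend on $\Delta'$. By \eqref{equivariance-eq},
\begin{equation} \label{invariance-eq}
P_A\circ\omega_f(g)=P_A\qquad\text{for all $g\in Z_A(F)$}.
\end{equation}

\section{Moduli with few units} \label{moduli-sec}

In this section $L$ is a number field of degree $d$ with ring of integers $\cO$, and $\Delta\subset\cO^\times$ is free abelian of rank $r$. Let $\cP$ be the set of primes which split completely in $L$, with finitely many primes removed. For a square-free product $c$ of primes in $\cP$, let $\Delta(c)$ be the kernel of $\Delta\to(\cO/c\cO)^\times$ and put $k(c):=[\Delta:\Delta(c)]$. Finally, let $C_y$ be the product of the primes $\ell\leq y$ in $\cP$.

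\subsection{Auxiliary results}

By Chebotarev's theorem, $\log C_y\sim\alpha y$ for some $\alpha>0$.

\begin{lemma} \label{lcm-lemma}
One has $\log k(C_y)=o(y)$ as $y\to\infty$.
\end{lemma}

\begin{proof}
The index $k(C_y)$ is at most the $r$-th power of $\lcm\{\ell-1:\ell\leq y\}$. Fix $\epsilon>0$. Prime powers up to $\epsilon y$, together with proper prime powers up to $y$, contribute $O(\epsilon y)+o(y)$ to the logarithm of this least common multiple. Any other contribution comes from a prime $\ell'\leq y$ such that $a\ell'+1$ is prime for some $a<1/\epsilon$. By Brun's sieve there are $O_\epsilon(y/\log^2y)$ such primes, and they contribute $o(y)$.
\end{proof}

The next lemma is a form of a theorem of Chevalley (\cite{Ch}).

\begin{lemma} \label{chevalley-lemma}
Let $B\subset L^\times$ be a finitely generated group. Let $\cQ\subset\cP$ have relative density $1$, and suppose that $B$ consists of units at the primes above $\cQ$. Then the map $\widehat B\to\prod_{\ell\in\cQ}(\cO/\ell\cO)^\times$ is injective.
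\end{lemma}

\begin{proof}
Let $\tilde L$ be the Galois closure of $L$. Its places above $\cQ$ have density $1$. By the Grunwald--Wang theorem (\cite[Theorem 9.1.11]{NSW}), if $a\in\tilde L^\times$ is locally an $M$-th power at a set of places of density $1$, then $a^2$ is an $M$-th power in $\tilde L$.

Let $i$ be the index of $B$ in its saturation in $\tilde L^\times$; it is finite by the $S$-unit theorem. Take $\hat a$ in the kernel and $M\geq1$, and choose $a\in B$ congruent to $\hat a$ modulo $\widehat B^{iM}$. Then $a$ is an $iM$-th power modulo every $\ell\in\cQ$. By Hensel's lemma and the theorem above, $a^2$ is an $iM$-th power in $\tilde L$, so $a^2\in B^M$. As $M$ is arbitrary, $\hat a^2=1$ and $\hat a=\pm1$. Finally, $-1$ is not in the kernel.
\end{proof}

\subsection{Choice of the moduli}

We measure how well a residue class is approximated by numbers of small height.

\begin{definition}
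For $\gamma\in\Delta/\Delta(c)$, let $h_c(\gamma)$ be the least $X\geq1$ with the following property. There are $\tau\in L^\times$ with $H(\tau)\leq X$ and a divisor $b\leq X$ of $c$ such that $\tau$ is integral at the primes dividing $c/b$ and $\tau\equiv\gamma\pmod{c/b}$.
\end{definition}

Write $S_X$ for the finite set of $\gamma\in\Delta$ with $H(\gamma)\leq X$.

\begin{proposition} \label{moduli-prop}
There is a sequence of square-free products $c\to\infty$ of primes in $\cP$ such that
\begin{enumerate}
\item $k(c)=c^{o(1)}$;
\item the number of $\gamma\in\Delta/\Delta(c)$ with $h_c(\gamma)\leq X$ is $O(X^{1/4})$, uniformly in $c$ and $X\geq1$;
\item for each fixed $X$ and all large $c$, every $\gamma$ with $h_c(\gamma)\leq X$ lies in the image of $S_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\epsilon:=1/(10(r+1))$. For each integer $z$ choose a divisor $c=c_z$ of $C_z$ which maximizes $c^\epsilon/k(c)$. Comparing $c$ with $c/b$ gives
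\begin{equation} \label{extremal1-eq}
[\Delta(c/b):\Delta(c)]\leq b^\epsilon\qquad\text{for all $b\mid c$}.
\end{equation}
For $y\leq z$, compare $c$ with $\lcm(c,C_y)$, whose index is at most $k(c)k(C_y)$. This gives
\begin{equation} \label{extremal2-eq}
C_y/\gcd(c,C_y)\leq k(C_y)^{1/\epsilon}=e^{o(y)},
\end{equation}
uniformly in $z$. Taking $y=z$ shows that $c\to\infty$ and proves (1).

To prove (2), let $X\geq2$ and $y:=\beta\log X$. By \eqref{extremal2-eq} we can fix the constant $\beta$ so that $c':=\gcd(c,C_y)$ exceeds $2^dX^4$ whenever $y\leq z$. Lemma \ref{lcm-lemma} gives $k(C_y)=O(X^{1/20})$. If $y>z$ then $k(c)\leq k(C_y)$ and we are done, so assume that $y\leq z$.

Suppose that $\gamma_1$ and $\gamma_2$ are congruent modulo $c'$ and satisfy $h_c(\gamma_i)\leq X$, with witnesses $(\tau_i,b_i)$. Then $\tau_1-\tau_2$ is congruent to $0$ modulo an integer which is at least $c'/X^2>2^dX^2$. On the other hand, $H(\tau_1-\tau_2)\leq2^dX^2$. Therefore $\tau_1=\tau_2$. It follows that $\gamma_1/\gamma_2\in\Delta(c/b)$ with $b=\lcm(b_1,b_2)\leq X^2$. By \eqref{extremal1-eq}, the order of $\gamma_1/\gamma_2$ in $\Delta/\Delta(c)$ is at most $X^{2\epsilon}$.

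An abelian group on $r$ generators has at most $M^{r+1}$ elements of order at most $M$. So each class modulo $c'$ contains at most $X^{1/5}$ of the elements being counted. There are at most $k(C_y)$ classes, and (2) follows.

For (3), pass to a subsequence along which each $\ell$ either eventually divides $c$ or eventually does not. By \eqref{extremal2-eq}, the set $\cQ$ of primes of the first kind has relative density $1$ in $\cP$. Suppose that (3) fails for some $X$. By Northcott's theorem and compactness, there is a further subsequence of counterexamples $\gamma_c\in\Delta$ which have the same witness $(\tau,b)$ and converge to some $\hat\gamma\in\widehat\Delta$.

Then $\tau$ and $\hat\gamma$ agree modulo every $\ell\in\cQ$ not dividing $b$. By Lemma \ref{chevalley-lemma} they agree in the completion of $\langle\Delta,\tau\rangle$. Hence $\tau\in\Delta$ and $\hat\gamma=\tau$ in $\widehat\Delta$. In particular $\gamma_c\equiv\tau\pmod b$ for large $c$, and so $\gamma_c\equiv\tau\pmod c$. Since $\tau\in S_X$, this is a contradiction.
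\end{proof}

\section{The period of a single flat} \label{single-sec}

The goal of this section is the following

\begin{proposition} \label{nonzero-prop}
For every $\Gamma$-compact maximal flat $A$, the linear form $P_A$ is non-zero.
\end{proposition}

\subsection{Finite-dimensional quotients}

Call a lattice $\Lambda\subset V$ \emph{even} if $\{\Lambda,\Lambda\}\subset2\Z$, and let $\Lambda^*$ be its dual. Let $\cH_\Lambda\subset\cS_f$ be the subspace fixed by $\rho_f(\widehat\Lambda)$. Each $\varphi\in\cS_\infty$ gives an element $\theta_\varphi:=\Theta(\varphi\otimes\cdot)$ of the dual space $\cH_\Lambda^\vee$.

\begin{lemma} \label{poisson-lemma}
The space $\cH_\Lambda$ has dimension $n_\Lambda:=[\Lambda^*:\Lambda]^{1/2}$. As $w$ runs over representatives of $\Lambda^*/\Lambda$, the unitary operators $\rho_f(w)$ form an orthogonal basis of $\End(\cH_\Lambda)$. After rescaling the inner product of $\cH_\Lambda^\vee$ by a positive constant,
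\begin{equation} \label{poisson-eq}
\langle\theta_\varphi,\theta_{\varphi'}\rangle=\sum_{\lambda\in\Lambda}\langle\rho_\infty(\lambda)\varphi,\varphi'\rangle.
\end{equation}
\end{lemma}

\begin{proof}
By the theory of elementary divisors we may choose $Y$ and $Y'$ so that $\Lambda=M\oplus M'$ with $M\subset Y$ and $M'\subset Y'$. Let $M''\subset Y$ be dual to $M'$. The characteristic functions of the cosets $y+\widehat M$, for $y\in M''/M$, form an orthogonal basis of $\cH_\Lambda$ and have equal norms. Up to scalars, the $\rho_f(w)$ are the products of the translations and the characters of $M''/M$. This proves the first two claims.

Up to a positive constant, the left-hand side of \eqref{poisson-eq} is
\[ \sum_{a\in M}\sum_{y\in M''}\varphi(y+a)\overline{\varphi'(y)}. \]
Poisson summation in $y$ gives the right-hand side.
\end{proof}

\subsection{A bound for correlations} \label{correlation-subsec}

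In this subsection we assume that $V$ is a single block of $A$, with field $L$ of degree $d$ over $\Q$. Identify $V$ with $L$ in such a way that $\cO=\cO_L$ is even, and fix an integer $\nu\geq1$ with $\cO^*\subset\nu^{-1}\cO$. Shrink $\Delta$ so that it acts trivially on $\cH_\cO$ and its elements are congruent to $1$ modulo $2\nu$. Remove from $\cP$ the divisors of $2\nu$, and let $c$ run through the sequence of Proposition \ref{moduli-prop}. All implied constants below are independent of $c$.

The primes dividing $c$ split completely in $E$, so $c\cO_E=\fr c\bar{\fr c}$ for some ideal $\fr c$. Put
\[ \Lambda:=\fr c\cO,\qquad\fr l:=\nu^{-1}\bar{\fr c}^{-1}\cO. \]
Then $\Lambda^*=\bar{\fr c}^{-1}\cO^*$, and we have
\[ \Lambda^*\subset\fr l,\qquad\Lambda=\nu c\fr l,\qquad\Nm\fr l=\nu^{-d}c^{-d/2},\qquad n_\Lambda\geq c^{d/2}. \]
For $\gamma\in\Delta$ and $w\in\Lambda^*$, let $U(\gamma)$ and $R(w)$ be the unitary operators on $\cH_\Lambda^\vee$ contragredient to $\omega_f(\gamma)$ and $\rho_f(w)$. By the invariance of $\Theta$,
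\[ U(\gamma)\theta_\varphi=\theta_{\omega_\infty(\gamma)\varphi},\qquad R(w)\theta_\varphi=\theta_{\rho_\infty(w)\varphi},\qquad U(\gamma)R(w)U(\gamma)^{-1}=R(\gamma w). \]

The group $\Delta(c)$ acts trivially on $\cH_\Lambda$. Indeed, if $\gamma\in\Delta(c)$ then $(\gamma-1)\Lambda^*\subset2\Lambda$. So $\omega_f(\gamma)$ commutes on $\cH_\Lambda$ with all the $\rho_f(w)$, and it is a scalar by Lemma \ref{poisson-lemma}. The scalar is $1$ because $\cH_\cO\subset\cH_\Lambda$.

\begin{lemma} \label{correlation-lemma}
Fix $\xi\in\cS_\infty$ and put $e:=\theta_\xi$. For all $\gamma\in\Delta$,
\[ |\langle U(\gamma)e,e\rangle|\ll h_c(\gamma)^{-1/2}+c^{-d/4}. \]
\end{lemma}

\begin{proof}
The function $g(w):=|\langle\rho_\infty(w)\xi,\xi\rangle|$ on $V_\R$ is rapidly decreasing. By \eqref{poisson-eq}, $|\langle R(w)e,e\rangle|\leq\sum_{\lambda\in\Lambda}g(w+\lambda)$. Expand the rank one operators attached to $U(\gamma)e$ and $e$ in the orthogonal basis $R(w)$. This gives
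\[ |\langle U(\gamma)e,e\rangle|^2=\frac1{n_\Lambda}\sum_{w\in\Lambda^*/\Lambda}\langle R(\gamma^{-1}w)e,e\rangle\overline{\langle R(w)e,e\rangle}\leq c^{-d/2}\sum_{(w,w')\in M_\gamma}g(w)g(w'), \]
where $M_\gamma:=\{(w,w')\in\fr l\times\fr l:w'-\gamma w\in c\fr l\}$.

Let $\Omega$ be the region where all conjugates of $w$ and $w'$ have absolute value at most $1/(2\nu)$, and put $\kappa:=\#(M_\gamma\cap\Omega)$. Tile $V_\R\times V_\R$ by translates of a fixed cube whose difference set lies in $\Omega$. Each tile contains at most $\kappa$ points of $M_\gamma$, so
\begin{equation} \label{kappa-eq}
|\langle U(\gamma)e,e\rangle|^2\ll c^{-d/2}\kappa.
\end{equation}
This proves the lemma if $\kappa=1$, so assume that $\kappa>1$.

A non-zero point of $M_\gamma\cap\Omega$ has both coordinates non-zero, since $\Nm(c\fr l)>(2\nu)^{-d}$. The determinant of two such points lies in $c\fr l^2$, an ideal of norm $\nu^{-2d}$. Its conjugates are bounded by $1/(2\nu^2)$, so it vanishes. Hence all points of $M_\gamma\cap\Omega$ have the form $(w,\tau w)$ for a single $\tau\in L^\times$. Put
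\[ \fr a:=\{a\in\cO:a(\tau-\gamma)\in c\cO\},\qquad X:=\Nm\fr a\cdot\prod_\sigma\max(1,|\sigma\tau|). \]
Since $\fr a\tau\subset\cO$, we have $H(\tau)\leq X$. Taking $b=\gcd(c,\Nm\fr a)$ shows that $h_c(\gamma)\leq X$.

Our points correspond to the $w\in\fr l\fr a$ with $|\sigma w|\leq t_\sigma$ for all $\sigma$, where $t_\sigma:=(2\nu\max(1,|\sigma\tau|))^{-1}$. Put
\[ t:=\Nm(\fr l\fr a)^{-1}\prod_\sigma t_\sigma=2^{-d}c^{d/2}/X. \]
There is a non-zero such $w$, so $t\geq1$. Cut each of the $d/2$ discs of radius $t_\sigma$ into $O(t^{2/d})$ pieces of diameter less than $t_\sigma t^{-1/d}$. A product of pieces contains at most one element of $\fr l\fr a$, because the difference of two would have norm less than $\Nm(\fr l\fr a)$. Thus $\kappa\ll t\leq c^{d/2}/h_c(\gamma)$, and \eqref{kappa-eq} gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{nonzero-prop}}

By Lemma \ref{block-lemma} and (W3), the form $P_A$ is a non-zero multiple of the tensor product of the periods of the blocks and of the functional $\Theta(1\otimes\cdot)$ for $V_0$. The last factor is non-zero, as one sees by applying \eqref{poisson-eq} to a large multiple of a lattice. We may therefore assume that we are in the setting of \S\ref{correlation-subsec}.

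Let $\mathcal F\subset A$ be a fundamental parallelotope for $\Delta$. Put $\xi:=\int_{\mathcal F}\Phi\in\cS_\infty$ and $e:=\theta_\xi$. Then $\omega_\infty(\gamma)\xi=\int_{\gamma\mathcal F}\Phi$, so \eqref{positive-eq} gives
\[ \langle\omega_\infty(\gamma)\xi,\xi\rangle>0\qquad\text{for all $\gamma\in\Delta$}. \]
Furthermore, the restriction of $P_A$ to $\cH_\Lambda$ is a non-zero multiple of $\sum_{\gamma\in\Delta/\Delta(c)}U(\gamma)e$. It suffices to show that the inner product $\Sigma_c$ of this sum with $e$ is non-zero for some $c$.

Fix $X\geq1$. For large $c$ the set $S_X$, which contains $1$, injects into $\Delta/\Delta(c)$. A given non-zero element of $\cO$ lies in $\Lambda$ for only finitely many $c$. So \eqref{poisson-eq} shows that $\langle U(\gamma)e,e\rangle$ tends to $\langle\omega_\infty(\gamma)\xi,\xi\rangle$ for each $\gamma\in S_X$.

By part (3) of Proposition \ref{moduli-prop}, the remaining classes satisfy $h_c(\gamma)>X$ when $c$ is large. By Lemma \ref{correlation-lemma} and part (2), summed dyadically, they contribute $O(X^{-1/4}+k(c)c^{-d/4})$. Using part (1) we obtain
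\[ \liminf_{c\to\infty}\,\mathrm{Re}\,\Sigma_c\geq\|\xi\|^2-O(X^{-1/4}). \]
The right-hand side is positive for large $X$. \qed

\section{Separation of flats at a split place} \label{separation-sec}

Let $A_1,\dots,A_m$ be distinct $\Gamma$-compact maximal flats. Fix a prime $\ell$ which splits completely in the fields of all their blocks, a place $v\mid\ell$ of $F$ and a place $w\mid v$ of $E$. Then $V_w$ is a vector space over $\Q_\ell$, and we write $\cS_f=\cS(V_w)\otimes\cS^v$ as in (W4). A linear form on $\cS_f$ is said to \emph{vanish on} an open set $O\subset V_w$ if it kills $\cS(O)\otimes\cS^v$. Its \emph{support} is the complement of the largest such set.

\subsection{The support of a period} \label{support-subsec}

Let $A$ be one of our flats. The space $V_w$ is the direct sum of the eigenlines of the fields $L_b$ and, if it is non-zero, of $V_{0,w}$. We call these the \emph{summands}. The group $Z_A(F_v)$ is the product of their general linear groups.

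For each summand $W$ there is an element $t_W\in Z_A(F)$ with the following properties:
\begin{itemize}
\item it acts on $W$ by a scalar of absolute value less than $1$;
\item it acts on the other summands by scalars in $\Z_\ell^\times$;
\item every vector of $\cS^v$ is fixed by a positive power of it.
\end{itemize}
Indeed, suppose that $W$ corresponds to a prime $\fr P$ of $L_b$ above $w$. Take $t_W:=\pi/\bar\pi\in T_b(F)$, where $\pi$ generates a power of $\fr P$ and the bar is the adjoint involution. This element is a unit away from $v$. For $W=V_{0,w}$, use the prime $w$ of $E$ in the same way.

\begin{lemma} \label{support-lemma}
The support of $P_A$ is all of $V_w$.
\end{lemma}

\begin{proof}
The support $\Sigma$ is non-empty by Proposition \ref{nonzero-prop} and is stable under $Z_A(F)$ by \eqref{invariance-eq}. The Cayley transform shows that $Z_A$ is a rational variety, so $Z_A(F)$ is dense in $Z_A(F_v)$. Hence $\Sigma$ is stable under $Z_A(F_v)$. The vectors with non-zero component in every summand form a dense orbit, and it is enough to show that $\Sigma$ meets it.

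Choose $x\in\Sigma$ with the largest number of non-zero components, and suppose that its component in some summand $W$ vanishes. Let $W'$ be the sum of the other summands. Let $O$ be the set of vectors whose components are non-zero wherever those of $x$ are. Then $O$ is open and stable under $t_W$, and $\Sigma\cap O\subset W'$.

Pick $f\in\cS(O)$ and $u\in\cS^v$ with $P_A(f\otimes u)\neq0$. Some positive power $t$ of $t_W$ fixes $u$ and satisfies $f\circ t^{-1}=f$ on $W'$. The locally constant function $f\circ t^{-1}-f$ then vanishes on $\Sigma$, so
\[ P_A\bigl((f\circ t^{-1})\otimes u\bigr)=P_A(f\otimes u). \]
By \eqref{invariance-eq} and (W4), the absolute values of the two sides differ by the factor $|\det t|^{1/2}\neq1$. This is a contradiction.
\end{proof}

\subsection{Transversality}

Let $(V_1,L)$ be a block of one of the flats and let $W\subset V_{1,w}$ be an eigenline of $L$. Let $W'\subset V_w$ be the hyperplane spanned by the other eigenlines of $L$ in $V_{1,w}$ and by $(V_1^\perp)_w$.

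\begin{lemma} \label{hyperplane-lemma}
Suppose that $\Delta'\simeq\Z^r$ is a subgroup of $\Gamma$ which acts cocompactly by translations on a maximal flat $A'$. If $\Delta'$ preserves $W'$ then $(V_1,L)$ is a block of $A'$.
\end{lemma}

\begin{proof}
Let $L$ act by zero on $V_1^\perp$. Then $W'$ is the kernel of a primitive idempotent $\varepsilon$ of $L\otimes_EE_w$, and $\varepsilon\gamma=\varepsilon\gamma\varepsilon$ for all $\gamma\in\Delta'$. By Galois conjugation over $E$, this identity holds for every primitive idempotent of $L\otimes_E\bar E$.

It follows that $\gamma$ preserves $V_1^\perp$, hence $V_1$, and that it acts on $V_1$ through an element of $L$. In particular $V_1$ is an isotypic $E[\Delta']$-module.

Now $\Delta'$ preserves an isotropic eigenline of $L$ in $V_{1,\R}$. The weight spaces of $\Delta'$ other than the lines of $A'$ are definite, so this is a line of $A'$. Thus $V_1$ is contained in the space of a block of $A'$. That space is a simple $E[\Delta']$-module, so it equals $V_1$. Its field is contained in $L$ and has the same degree.
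\end{proof}

Write the points of $V_w=W\oplus W'$ as $(x_1,x')$ with $x_1\in\Q_\ell$. For $N\in\End(V_w)$ let $\lambda_N(x')$ be the first coordinate of $N(0,x')$. The linear form $\lambda_N$ is zero exactly when $N$ preserves $W'$.

\begin{lemma} \label{transverse-lemma}
Let $B\subset W'$ be a compact open set on which $|\lambda_N|$ is a non-zero constant. Let $D$ be a distribution on $V_w$ which is invariant under $\exp(sN)$ for all small $s\in\Q_\ell$. Then there is a constant $C$ such that
\[ D(f_1\otimes1_B)=C\int_{\Q_\ell}f_1 \]
for all $f_1\in\cS(\Q_\ell)$ supported in a sufficiently small neighbourhood of $0$.
\end{lemma}

\begin{proof}
Let $J\subset\Q_\ell$ be a small compact open subgroup, and consider $\Psi(s,x'):=\exp(sN)(0,x')$ on $J\times B$. By the inverse function theorem and compactness, $\Psi$ is an open embedding. Its image lies in $\Q_\ell\times B$ and is a neighbourhood of $\{0\}\times B$. For fixed $x'$, the first coordinate of $\Psi(s,x')$ vanishes at $s=0$ and multiplies distances by the constant $|\lambda_N|$.

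The pull-back of $D$ is invariant under translations by $J$, so it has the form $ds\otimes D'$. If $f_1$ is supported near $0$, then the integral over $s$ of $(f_1\otimes1_B)\circ\Psi$ equals $|\lambda_N|^{-1}\int f_1$ for every $x'\in B$. We can take $C=|\lambda_N|^{-1}D'(1_B)$.
\end{proof}

\subsection{Independence of the periods}

We can now prove the main result of this section. It is stated in a stronger form than we need so that it can be proved by induction.

\begin{theorem} \label{independence-thm}
No non-trivial linear combination of $P_{A_1},\dots,P_{A_m}$ vanishes on a non-empty Zariski open subset of $V_w$. In particular, these linear forms are linearly independent.
\end{theorem}

\begin{proof}
Suppose that $\sum_ic_iP_{A_i}$ vanishes on $\{h\neq0\}$ for a non-zero polynomial $h$. Choose such a relation, for any $h$, with the least number of non-zero coefficients, and discard the other flats. By Lemma \ref{support-lemma} there are at least two terms.

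Since $A_1\neq A_2$, some block $(V_1,L)$ of $A_1$ is not a block of $A_2$. Let $I$ be the set of $i$ such that $(V_1,L)$ is a block of $A_i$, and put
\[ Q:=\sum_{i\in I}c_iP_{A_i}. \]
By minimality, $Q$ vanishes on no non-empty Zariski open set. Choose $W$ and $W'$ for this block as above. The element $t_W$ of \S\ref{support-subsec} belongs to $Z_{A_i}(F)$ for every $i\in I$, so $Q$ is invariant under it.

For $i\notin I$ let $\Delta_i\subset Z_{A_i}(F)$ be a translation group of $A_i$. The determinants of its elements are units of $E$ of absolute value $1$ at every archimedean place, hence roots of unity. After shrinking $\Delta_i$, we may assume that its elements have determinant $1$ and are close to the identity in $\GL(V_w)$. By Lemma \ref{hyperplane-lemma} some $\gamma_i\in\Delta_i$ does not preserve $W'$. Then $N_i:=\log\gamma_i$ satisfies $\lambda_{N_i}\neq0$.

Write $h=x_1^a\bigl(h_0(x')+x_1h_1(x_1,x')\bigr)$ with $h_0\neq0$. The form $Q$ does not vanish on the set where
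\[ x_1\,h_0(x')\prod_{i\notin I}\lambda_{N_i}(x')\neq0. \]
Therefore $Q(f_1\otimes1_B\otimes u)\neq0$ for some $f_1\in\cS(\Q_\ell^\times)$, some $u\in\cS^v$ and some compact open $B\subset W'$ on which $|h_0|$ and all the $|\lambda_{N_i}|$ are non-zero constants.

Let $t$ be a positive power of $t_W$ which fixes $u$ and preserves $B$. It acts on $W$ by a scalar $\varpi$ with $|\varpi|<1$. For $k\geq0$ put
\[ f^{(k)}(x_1,x'):=f_1(\varpi^{-k}x_1)1_B(x'). \]
The invariance of $Q$ under $t$ and (W4) give
\begin{equation} \label{large-eq}
|Q(f^{(k)}\otimes u)|=|\varpi|^{k/2}\,|Q(f^{(0)}\otimes u)|.
\end{equation}

Now let $i\notin I$. The distribution $f\mapsto P_{A_i}(f\otimes u)$ is invariant under every power of $\gamma_i$ which fixes $u$. Test functions have open stabilizers, so it is invariant under $\exp(sN_i)$ for all small $s$. Lemma \ref{transverse-lemma} yields
\begin{equation} \label{small-eq}
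P_{A_i}(f^{(k)}\otimes u)=O(|\varpi|^k).
\end{equation}

For large $k$ the function $f^{(k)}$ is supported in $\{h\neq0\}$. Hence
\[ Q(f^{(k)}\otimes u)=-\sum_{i\notin I}c_iP_{A_i}(f^{(k)}\otimes u). \]
As $k\to\infty$, this contradicts \eqref{large-eq} and \eqref{small-eq}.
\end{proof}

\section{Homological results and consequences}

\subsection{Proof of Theorem \ref{main-thm}}

By Theorem \ref{independence-thm} there are $u_1,\dots,u_m\in\cS_f$ with $P_{A_i}(u_j)=\delta_{ij}$. Let $K$ be a compact open subgroup fixing all the $u_j$, and let $\Gamma'$ be as in the statement. By \eqref{equivariance-eq}, the closed forms $\eta_{u_j}$ descend to $\Gamma'\backslash\cD$. Their integrals over the classes $[A_i]$ form a diagonal matrix with non-zero diagonal entries. So the $[A_i]$ are linearly independent. \qed

\subsection{Orthogonal and symplectic groups}

We first record how Theorem \ref{main-thm} passes to subgroups.

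\begin{proposition} \label{subgroup-prop}
Let $\mathbf H\subset G$ be a connected semisimple $F$-subgroup such that $\mathbf H(F\otimes\R)$ has real rank $r$. Then the Question has a positive answer for every arithmetic subgroup of $\mathbf H(F)$.
\end{proposition}

\begin{proof}
The symmetric space of $\mathbf H$ embeds equivariantly in $\cD$ as a totally geodesic submanifold. Since the ranks agree, distinct compact maximal flats for $\mathbf H$ give distinct compact maximal flats for $G$. Let $\Gamma'$ be provided for these by Theorem \ref{main-thm}, and intersect it with the given arithmetic group. The classes of the flats for this intersection map to non-zero multiples of their classes for $\Gamma'$. They are therefore independent.
\end{proof}

The embeddings below are classical. For quaternionic forms of $\SO(n,1)$ they were used in \cite{RV} to produce cohomology.

\begin{proof}[Proof of Theorem \ref{classical-thm}]
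By the classification of arithmetic lattices in classical groups (\cite[Ch.\ 18]{WM}), the lattice is, up to isogeny and commensurability, an arithmetic subgroup of a group $\mathbf H$ over a totally real field $F$. This group is compact at all real places but one, and it is one of the following:
\begin{enumerate}
\item the special orthogonal group of a quadratic space over $F$;
\item the special unitary group of a skew-hermitian form of rank $(p+q)/2$ over a quaternion algebra $D$ which is split at all real places;
\item the unitary group of a hermitian form of rank $g$ over a quaternion algebra $D$, possibly split.
\end{enumerate}

In case (1), extend the quadratic form to a hermitian form over any CM extension $E$. The signatures are unchanged.

In cases (2) and (3), choose a CM extension $E/F$ in which no ramified place of $D$ splits. Then $D=E\oplus Ej$, where $j$ induces complex conjugation on $E$. The $E$-component of the form, multiplied by $\delta$ in case (2), is a non-degenerate $\mathbf H$-invariant hermitian form on the underlying $E$-vector space $V$. At each real place, $V_v$ is the standard complex representation of $\mathbf H(F_v)$. It is irreducible, so its invariant hermitian form is unique up to a real scalar. This form is definite at the compact places. At the remaining place it has, up to sign, signature $(p,q)$ in case (2) and $(g,g)$ in case (3).

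In every case $\mathbf H$ and $\U(V)$ have the same real rank, and Proposition \ref{subgroup-prop} applies.
\end{proof}

\subsection{Subgroups of lattices of rank one}

\begin{proof}[Proof of Corollary \ref{thin-coro}]
A non-elementary subgroup $\Gamma_0\subset\Gamma$ contains loxodromic elements $\gamma_1,\dots,\gamma_m$ with distinct axes. By Theorem \ref{main-thm} or Theorem \ref{classical-thm}, there is a torsion-free subgroup $\Gamma'$ of finite index in $\Gamma$ such that suitable powers of the $\gamma_i$ lie in $\Gamma'$ and are linearly independent in $H_1(\Gamma',\Q)$. Since $\Gamma'$ is finitely generated, some homomorphism $\Gamma'\to\Z^m$ takes these powers to independent vectors. The image of $\Gamma_0\cap\Gamma'$ has finite index in $\Z^m$, and so it is isomorphic to $\Z^m$.
\end{proof}

\end{document}
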